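\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Poi}{Poi}

\title{Distribution-free minimax estimation of trace functionals\\ and spectra of covariance operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X_1,\dots,X_n$ be independent copies of a random vector $X$ in a separable Hilbert space, with covariance operator $\Sigma$. The only distributional assumption is $\E\|X\|^2(X\otimes X)\preceq\Sigma$. It holds for every distribution in the unit ball and, after scaling, for Gaussian and many heavy-tailed distributions. It is shown that, for \emph{every} function $f$, estimating $\tr f(\Sigma)$ in this model is no harder than estimating $\sum_k f(\lambda_k)$ from a sample of a discrete distribution $(\lambda_k)$. The two minimax risks agree up to numerical factors in the risk and in the sample size, and both are given by one polynomial approximation problem on an interval. The minimax $\ell_1$-error for the whole sequence of eigenvalues in dimension $d$ is shown to be of the order
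\[
1\wedge\sqrt{\frac{d}{n\log(e+d^3/n)}}
\]
for all $n$ and $d$. Thus $O(d/\log d)$ observations determine the spectrum to any fixed accuracy, whatever the distribution. Sharp rates in terms of effective rank are also found for smooth trace functionals and for the spectral measure. The upper bounds rest on a dimension-free inequality for derivatives of all orders of $\tr f(\Sigma)$ in random directions.
\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_n$ be independent copies of a random vector $X$ in a real separable Hilbert space $\HH$, with $\E\|X\|^4<\infty$, and let $\Sigma:=\E(X\otimes X)$. We call $\Sigma$ the covariance operator, although $\E X=0$ is never needed. Write $\lambda(\Sigma)=(\lambda_1\ge\lambda_2\ge\dots)$ for its eigenvalues and $\mu_\Sigma:=\sum_{\lambda_k>0}\delta_{\lambda_k}$ for its spectral measure. A function $f$ with $f(0)=0$ defines the \emph{trace functional}
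\[
\tau_f(\Sigma):=\tr f(\Sigma)=\int f\,d\mu_\Sigma .
\]
We ask how well $\tau_f(\Sigma)$, $\mu_\Sigma$ and $\lambda(\Sigma)$ can be estimated when the dimension is large, so that the spectrum of the sample covariance $\hat\Sigma_n:=n^{-1}\sum_iX_i\otimes X_i$ is badly biased.

The sharpest known answers need a rigid model. Methods that invert the Marchenko--Pastur equation \cite{ElK,Dei} take $X$ to be a linear image of a vector with independent coordinates. Under the same assumption, Kong and Valiant \cite{KV} estimated $\tr\Sigma^j$ without bias by sums over cycles in the Gram matrix. Moment matching then recovers the spectrum, even for some sample sizes that are $o(d)$. The constant in their variance bound grows like $j^{Cj}$, so only a few moments can be used.

Our starting point is the paper of Koltchinskii \cite{Kol}. For Gaussian data with $\|\Sigma\|\lesssim1$ and effective rank $\tr\Sigma/\|\Sigma\|\le r\lesssim n$, and for $f$ with $s$ bounded derivatives, he constructed estimators of $\tau_f(\Sigma)$ and $\mu_\Sigma$ with error
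\begin{equation}\label{kol}
\sqrt{r/n}+r\,(r/n)^{s/2}.
\end{equation}
He left open whether this rate is optimal for a given $f$. Debiasing methods for general smooth functionals work under moment assumptions \cite{ZLZ,CK}, but they require an effective dimension that is $o(n)$. Independent coordinates are not available in kernel methods, where $X$ is a feature vector and $\Sigma$ has the spectrum of an integral operator. There the analysis has centred on plug-in estimators \cite{KG,Bach,OF}.

We assume only that
\begin{equation}\label{cond}
\E\,\|X\|^2(X\otimes X)\preceq\Sigma ,
\end{equation}
a condition familiar from stochastic approximation \cite{BM}. Let $\cP$ be the class of distributions that satisfy it. Since $(\tr\Sigma)^2\le\E\|X\|^4\le\tr\Sigma$, we have $\tr\Sigma\le1$ on $\cP$. Condition \eqref{cond} holds whenever $\|X\|\le1$. If $\E\langle X,u\rangle^4\le\kappa\langle\Sigma u,u\rangle^2$ for all $u$, then by the Cauchy--Schwarz inequality it holds for $X/\sqrt r$ with any $r\ge\kappa\tr\Sigma$. Centered Gaussian vectors have $\kappa=3$.

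The class $\cP$ contains a classical problem. Fix an orthonormal sequence $(\phi_k)$. Given $\lambda_k\ge0$ with $\sum_k\lambda_k\le1$, let $X=\pm\phi_k$ with probability $\lambda_k/2$ each, and $X=0$ otherwise. We call this a \emph{coordinate distribution}. The eigenvalues of $\Sigma$ are then the probabilities $\lambda_k$, and $\tau_f(\Sigma)$ is an additive functional of a discrete distribution. For that problem Valiant and Valiant \cite{VV} discovered that $d/\log d$ observations can suffice on an alphabet of size $d$. Sharp rates for particular functionals are in \cite{JVHW,WY}, the sorted probability vector is treated in \cite{HJW}, and general duality results are in \cite{VV2,PW}. These methods start from the number of times each symbol occurs. For a general $P\in\cP$ there are no such counts. The operators $X_i\otimes X_i$ do not commute, and with $n=o(d)$ observations the eigenvectors cannot be learned.

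Our main result is that this makes no difference: \emph{coordinate distributions are least favorable in $\cP$, up to numerical constants, for every trace functional and for the sequence of eigenvalues.} This determines the minimax risk for each individual $f$, with no smoothness assumption. By contrast, if one receives quantum copies of a density matrix $\Sigma$ instead of the vectors $X_i$, nearly $d^2$ copies are needed to learn the spectrum \cite{FOW}.

The estimators are $U$-statistics that estimate $\tr p(\Sigma)$ without bias, for polynomials $p$ whose degree may be of order $n$. The main step is to bound the terms of all orders in their Hoeffding decomposition. We realize the $k$-th derivative of $p'(\Sigma)$ in random directions as a block of $p'(B)$, for one non-self-adjoint operator $B$. Condition \eqref{cond} places the numerical range of $B$ in a union of discs $|\zeta-x|\le t\sqrt x$. On these discs $p'$ is controlled by a scalar Poisson variance, and the Crouzeix--Palencia theorem \cite{CP} transfers the scalar bound to $B$.

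Section \ref{main} states the results. Section \ref{var} contains the variance bounds and Section \ref{sup} their uniform versions. The upper bounds are completed in Section \ref{upper}, and the lower bounds are proved in Section \ref{lower}.

Throughout, $\lesssim$, $\gtrsim$ and $\asymp$ hide numerical constants, and a subscript shows any other dependence. For operators, $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the operator, nuclear and Hilbert--Schmidt norms, and $\langle A,B\rangle:=\tr(AB)$. For random variables, $\|\xi\|_{L_2}^2:=\E\xi^2$. We put $(n)_k:=n(n-1)\cdots(n-k+1)$ and use that $(n)_k\ge(n/e)^k$ for $k\le n$. For a polynomial map $F$, the derivative $D^kF(\Sigma)[B_1,\dots,B_k]$ is the coefficient of $z_1\cdots z_k$ in $F(\Sigma+\sum_iz_iB_i)$. In lower bounds $\HH$ is infinite-dimensional unless stated otherwise. The classical theorems of Bernstein, Jackson and de la Vall\'ee Poussin can be found in \cite{DL}.

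\section{Main results}\label{main}

For a polynomial $p(x)=\sum_{j=1}^Ka_jx^j$ with $K\le n$, let
\[
U_n(p):=\sum_{j=1}^K\frac{a_j}{(n)_j}\sum_{i_1,\dots,i_j\ \rm distinct}
\langle X_{i_1},X_{i_2}\rangle\langle X_{i_2},X_{i_3}\rangle\cdots\langle X_{i_j},X_{i_1}\rangle .
\]
This is the symmetrized form of the cycle estimator of \cite{KV}, and $\E U_n(p)=\tau_p(\Sigma)$. We compare its variance with
\[
V_n(p,x):=\sum_{j\ge1}\frac{x^j\,p^{(j)}(x)^2}{j!\,n^j},
\]
which is the variance of the unbiased estimator of $p(x)$ from one $\Poi(nx)$ observation. Call $w:(0,a]\to[0,\infty)$ \emph{quasi-concave} if $w(x)$ is nondecreasing and $w(x)/x$ is nonincreasing, and set $w(0):=0$.

\begin{theorem}\label{thvar}
Let $P\in\cP$, and let $p$ be a polynomial of degree at most $n$ with $p(0)=0$. Suppose that $V_n(p,x)\le w(x)$ for $0<x\le\|\Sigma\|$, where $w$ is quasi-concave. Then
\[
\Var U_N(p)\le\tau_w(\Sigma)\qquad\text{for all }N\ge500n .
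\]
\end{theorem}

Now fix $a\in(0,1/2]$ and a quasi-concave $w$ with $2x\le w(x)\le1$ on $(0,a]$. Let
\[
\cP(a,w):=\{P\in\cP:\ \|\Sigma\|\le a,\ \tau_w(\Sigma)\le1\},
\]
and let $\cD(a,w)$ consist of the coordinate distributions in $\cP(a,w)$. Up to constants, the choice $w(x)=2x$, $a=1/r$ describes effective rank $r$. The choice $w(x)=2x\vee d^{-1}$ describes rank $d$, and $w(x)=2x\vee(x^\alpha/A)$, with $0<\alpha<1\le A$, describes a Schatten ball.

Let $f:[0,a]\to\mathbb R$ be any function with $f(0)=0$ and $f/w$ bounded, so that $\tau_f$ is defined on $\cP(a,w)$. For a class $\mathcal C$ of distributions, put
\[
R_n(f;\mathcal C):=\inf_T\sup_{P\in\mathcal C}\|T(X_1,\dots,X_n)-\tau_f(\Sigma)\|_{L_2}.
\]
Let $\rho_n(f)$ be the infimum of the numbers $\rho>0$ for which some polynomial $p$ of degree at most $n$, with $p(0)=0$, satisfies
\begin{equation}\label{rho}
|f(x)-p(x)|\le\rho\,w(x)\quad\text{and}\quad V_n(p,x)\le\rho^2w(x),\qquad0<x\le a .
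\end{equation}

\begin{theorem}\label{thall}
For all such $a,w,f$ and all $n\ge1$,
\[
R_{500n}\bigl(f;\cP(a,w)\bigr)\le2\rho_n(f)\qquad\text{and}\qquad\rho_{8n}(f)\lesssim R_n\bigl(f;\cD(a,w)\bigr).
\]
Consequently, with a numerical constant,
\[
R_{4000n}\bigl(f;\cP(a,w)\bigr)\lesssim R_n\bigl(f;\cD(a,w)\bigr)\le R_n\bigl(f;\cP(a,w)\bigr).
\]
\end{theorem}

\begin{remark}
Any risk bound for an additive functional over $\cD(a,w)$, whatever estimator achieves it, therefore yields the same bound for the trace functional over $\cP(a,w)$, up to constants. The numbers $500$ and $8$ have not been optimized. The proof of the second inequality adapts the duality method of \cite{VV2,PW}. The main contribution of the theorem is the passage from $\cD$ to $\cP$.
\end{remark}

Next we estimate all the eigenvalues. For an integer $d\ge1$, let
$\cP_d:=\{P\in\cP:\tr\Sigma^{1/2}\le\sqrt d\}$.
This class contains every $P\in\cP$ for which $\Sigma$ has rank at most $d$.

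\begin{theorem}\label{theig}
For all $n,d\ge1$,
\[
\inf_{\hat\lambda}\sup_{P\in\cP_d}\Bigl\|\sum_k|\hat\lambda_k-\lambda_k(\Sigma)|\Bigr\|_{L_2}
\asymp1\wedge\sqrt{\frac{d}{n\log(e+d^3/n)}} .
\]
The lower bound already holds for coordinate distributions in $\mathbb R^d$.
\end{theorem}

\begin{remark}
The sample size needed for a small $\ell_1$-error $\varepsilon$ is thus of the order
\[
\frac{d}{\varepsilon^2\log(e+\varepsilon d)} .
\]
The sample eigenvalues need $n\gtrsim d$ even for constant accuracy, since $\hat\Sigma_n$ has rank at most $n$. For coordinate distributions, the rate was found in \cite{HJW} up to a factor $n^{o(1)}$, and up to constants when $d\ge n^{1/3+\epsilon}$. Our estimator depends only on the Gram matrix. It therefore applies to the integral operator of any positive definite kernel bounded by one, with a separable feature space, under any sampling distribution.
\end{remark}

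Finally, we return to the scaling and the function classes of \cite{Kol}. For $r\ge1$, let $\cQ_r$ be the class of distributions with
\[
\|\Sigma\|\le1\quad\text{and}\quad\E\|X\|^2(X\otimes X)\preceq r\Sigma .
\]
Then $\tr\Sigma\le r$ on $\cQ_r$, and $\cQ_1=\cP$. For an integer $s\ge2$, let $\cF_s$ be the set of $f\in C^s(\mathbb R_+)$ with $f(0)=0$ and $\max_{1\le j\le s}\|f^{(j)}\|_\infty\le1$. Write $\|\nu\|_{\cF_s}:=\sup_{f\in\cF_s}|\int f\,d\nu|$. For $r\ge2$, put
\[
\delta=\delta_{n,r}:=\frac{\log\bigl(1+\sqrt{(r\log r)/n}\,\bigr)}{\log r}.
\]

\begin{theorem}\label{thsmooth}
For all $n\ge1$, $r\ge2$ and $s\ge2$,
\[
\sup_{f\in\cF_s}R_n(f;\cQ_r)\ \asymp_s\ \inf_{\hat\mu}\sup_{P\in\cQ_r}\bigl\|\|\hat\mu-\mu_\Sigma\|_{\cF_s}\bigr\|_{L_2}\ \asymp_s\ \frac r{\sqrt n}+r\delta^s .
\]
The rate is attained by a signed measure $\hat\mu_n$ that satisfies, for all $P\in\cQ_r$,
\begin{equation}\label{lin}
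\Bigl\|\sup_{f\in\cF_s}\Bigl|\int f\,d(\hat\mu_n-\mu_\Sigma)-\langle f'(\Sigma),\hat\Sigma_n-\Sigma\rangle\Bigr|\Bigr\|_{L_2}
\lesssim_s\frac{r\delta^{1/4}}{\sqrt n}+r\delta^s .
\end{equation}
\end{theorem}

\begin{remark}
We always have $r\delta^s\le r\,(r/(n\log r))^{s/2}$. So the second term of \eqref{kol} can be reduced by the factor $(\log r)^{s/2}$ under a fourth moment condition alone. The error can be $o(r)$ even when $r\gg n$. For $r\asymp n$, for instance, $\delta\asymp\log\log n/\log n$. If $r=o(n^{1-1/s}\log n)$, the right side of \eqref{lin} is $o(r/\sqrt n)$, so $\hat\mu_n$ is asymptotically linear at the minimax scale. If $r/(n^{1-1/s}\log n)\to\infty$, no estimator attains the rate $r/\sqrt n$.
\end{remark}

\begin{remark}
The lower bounds concern the distribution-free classes, and we do not claim optimality within the Gaussian submodel. There quadratic forms concentrate, which is why the first term of \eqref{kol} is smaller than $r/\sqrt n$. In $\cQ_r$ the term $r/\sqrt n$ is unavoidable even for $\tr\Sigma$. We do not study the cost of computing the estimators.
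\end{remark}

\section{Variance bounds for polynomial trace functionals}\label{var}

Let $Z_i:=X_i\otimes X_i-\Sigma$. Under \eqref{cond},
\begin{equation}\label{Z}
\E Z_i=0,\qquad\E Z_i^2\preceq\Sigma,\qquad
\E\langle G,Z_i\rangle^2\le\E\|X\|^2\|GX\|^2\le\tr(G^2\Sigma)
\end{equation}
for every bounded self-adjoint $G$. Given a polynomial $p$ with $p(0)=0$, put
\[
\sigma_k^2:=\E\bigl(D^k\tau_p(\Sigma)[Z_1,\dots,Z_k]\bigr)^2 .
\]
We first record the Hoeffding decomposition of $U_n(p)$.

\begin{lemma}\label{hoef}
If $p$ has degree $K\le n$, then $U_n(p)-\tau_p(\Sigma)=\sum_{k=1}^KH_k$, where the $H_k$ are centered and uncorrelated,
\[
H_1=\langle p'(\Sigma),\hat\Sigma_n-\Sigma\rangle\qquad\text{and}\qquad
\E H_k^2\le\frac{(e/n)^k\sigma_k^2}{k!}.
\]
\end{lemma}

\begin{proof}
Each cycle in $U_n(p)$ equals $\tr\bigl((\Sigma+Z_{i_1})\cdots(\Sigma+Z_{i_j})\bigr)$. Expand the products. The terms with $k$ random factors add up to
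\[
H_k=\frac1{(n)_k}\sum_{i_1<\dots<i_k}D^k\tau_p(\Sigma)[Z_{i_1},\dots,Z_{i_k}].
\]
Summands with different index sets are orthogonal, because they are multilinear in independent centered variables. Hence $\E H_k^2=\sigma_k^2/(k!\,(n)_k)$.
\end{proof}

The next proposition is the central inequality of the paper. Its proof uses the theorem of Crouzeix and Palencia \cite{CP}: for every bounded operator $B$ in a complex Hilbert space and every polynomial $q$,
\begin{equation}\label{CP}
\|q(B)\|\le(1+\sqrt2)\sup_{\zeta\in W(B)}|q(\zeta)|,\qquad
W(B):=\{\langle B\xi,\xi\rangle:\|\xi\|=1\}.
\end{equation}
It also represents independent variables by creation operators, a standard device in quantum probability.

\begin{proposition}\label{key}
Let $P\in\cP$, $t>0$, and let $w$ be quasi-concave. Suppose that
\begin{equation}\label{disc}
x\,|p'(\zeta)|^2\le w(x)\quad\text{whenever }0<x\le\|\Sigma\|,\ \zeta\in\mathbb C,\ |\zeta-x|\le t\sqrt x .
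\end{equation}
Then, for all $k\ge1$,
\[
\sigma_{k+1}^2\le53\,(2k/t)^{2k}\,\tau_w(\Sigma).
\]
\end{proposition}

\begin{proof}
Put $h:=p'$ and $G:=D^kh(\Sigma)[Z_1,\dots,Z_k]$. The operator $G$ is self-adjoint, and
\[
D^{k+1}\tau_p(\Sigma)[Z_1,\dots,Z_{k+1}]=\langle G,Z_{k+1}\rangle .
\]
By \eqref{Z}, applied conditionally on $G$, we have $\sigma_{k+1}^2\le\sum_l\lambda_l\E\|Gv_l\|^2$, where $(v_l)$ is an orthonormal eigenbasis of $\Sigma$. Let $u:=t/2$. It is enough to prove that, for a unit eigenvector $v$ with eigenvalue $\lambda>0$,
\begin{equation}\label{goal}
\E\|Gv\|^2\le53\,(k/u)^{2k}m^2,\qquad m:=\sqrt{w(\lambda)/\lambda}.
\end{equation}

\emph{The operator $B$.} Let $\mathcal H$ be the orthogonal sum, over $S\subset\{1,\dots,k\}$, of the spaces of square integrable functions of $(X_i)_{i\in S}$ with values in the complexification of $\HH$. Let $\Sigma$ act on each component of $\xi=(\xi_S)\in\mathcal H$. Define
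\[
(A_i\xi)_S:=Z_i\,\xi_{S\setminus\{i\}}\ \text{ if }i\in S,\qquad(A_i\xi)_S:=0\ \text{ if }i\notin S .
\]
Since $Z_i$ is independent of $\xi_{S\setminus\{i\}}$, \eqref{Z} gives $\|A_i\xi\|^2\le\langle\Sigma\xi,\xi\rangle$. So $B:=\Sigma+(u/k)\sum_{i\le k}A_i$ is bounded, and
\begin{equation}\label{pert}
\|(B-\Sigma)\xi\|\le u\,\langle\Sigma\xi,\xi\rangle^{1/2}.
\end{equation}
In particular, every $\zeta\in W(B)$ satisfies
\begin{equation}\label{range}
|\zeta-x|\le u\sqrt x\quad\text{for some }x\in[0,\|\Sigma\|].
\end{equation}

Place $v$ in the component $S=\emptyset$, and expand $h(B)v$ into words in $\Sigma,A_1,\dots,A_k$. A word reaches the component $S=\{1,\dots,k\}$ only if it contains each $A_i$ exactly once. That component of $h(B)v$ is therefore $(u/k)^kGv$. Let $q$ be the polynomial $(h(\zeta)-h(\lambda))/(\zeta-\lambda)$. Then $h(B)v-h(\lambda)v=q(B)(B-\Sigma)v$, and \eqref{CP} and \eqref{pert} give
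\begin{equation}\label{red}
(u/k)^k\bigl(\E\|Gv\|^2\bigr)^{1/2}\le(1+\sqrt2)\,u\sqrt\lambda\sup_{W(B)}|q| .
\end{equation}

\emph{The scalar bound.} We claim that $u\sqrt\lambda\,|q(\zeta)|\le3m$ for all $\zeta$ and $x$ as in \eqref{range}. By \eqref{disc}, $|h|\le m$ on the disc $|\zeta-\lambda|\le2u\sqrt\lambda$. On this disc the maximum principle gives $u\sqrt\lambda|q|\le m$. Assume from now on that $|\zeta-\lambda|>2u\sqrt\lambda$.

If $x\ge\lambda/4$, quasi-concavity gives $w(x)/x\le4m^2$. Hence $|h(\zeta)|\le2m$ and $u\sqrt\lambda|q(\zeta)|\le3m/2$.

If $x<\lambda/4$, then $2u\sqrt\lambda<|\zeta-\lambda|\le\lambda+u\sqrt\lambda/2$, so $u\sqrt\lambda<2\lambda/3$. It follows that
\[
|\zeta-\lambda|\ge\lambda-\lambda/4-\lambda/3=5\lambda/12 .
\]
The point $x':=x\vee u^2$ lies in $(0,\lambda]$, and $|\zeta-x'|\le(x'-x)+u\sqrt x\le2u\sqrt{x'}$. By \eqref{disc} at $x'$, we get $|h(\zeta)|\le\sqrt{w(\lambda)}/u=m\sqrt\lambda/u$. Thus $u\sqrt\lambda|q(\zeta)|\le12m/5+m/2<3m$.

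This proves the claim. Since $9(1+\sqrt2)^2<53$, \eqref{red} implies \eqref{goal}.
\end{proof}

For polynomials of moderate degree, the following consequence is convenient.

\begin{proposition}\label{poly}
Let $r\ge1$ and $P\in\cQ_r$. Let $p$ have degree at most $K\le n$, with $p(0)=0$ and $|p'|\le M$ on $[0,2]$. Then $\E H_1^2\le r^2M^2/n$, and this holds without any restriction on the degree if $H_1:=\langle p'(\Sigma),\hat\Sigma_n-\Sigma\rangle$. Moreover, for a numerical constant $C_0$,
\[
\E\bigl(U_n(p)-\tau_p(\Sigma)-H_1\bigr)^2\lesssim\frac{r^2M^2}n\Bigl[\Bigl(1+\frac{C_0Kr}n\Bigr)^K-1\Bigr].
\]
\end{proposition}

\begin{proof}
Replace $X$ by $X/\sqrt r$, whose law is in $\cP$, and $p$ by $\tilde p(x):=p(rx)$. This changes none of $U_n(p)$, $\tau_p(\Sigma)$ and $H_1$. The first claim then follows from \eqref{Z}.

Let $0<x\le1/r$ and $|\zeta-x|\le t\sqrt x$. The square root $z$ of $r\zeta$ with $\operatorname{Re}z\ge0$ satisfies $|z-\sqrt{rx}|\le t\sqrt r$. The polynomial $y\mapsto p'(y^2)$ has degree less than $2K$, and it is bounded by $M$ for real $y$ with $|y-\sqrt{rx}|\le2/5$. By Bernstein's inequality on ellipses, a polynomial of degree $D$ bounded by one on $[-1,1]$ is bounded by $(|y|+\sqrt{1+|y|^2})^D\le e^{D|y|}$ at $y\in\mathbb C$. Therefore $|\tilde p'(\zeta)|\le rMe^{5Kt\sqrt r}$.

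Apply Proposition \ref{key} with $t=k/(K\sqrt r)$ and $w(x)=r^2M^2e^{10k}x$. It gives
\[
\sigma_{k+1}^2\le53\,r^2M^2(4e^{10}K^2r)^k .
\]
Insert this into Lemma \ref{hoef}, use $K^k/k!\le e^k\binom Kk$, and sum over $1\le k<K$.
\end{proof}

\section{Bounds on sup-norms over classes of test functions}\label{sup}

In this section $x(\theta):=2-2\cos\theta$. This maps $[0,\pi]$ onto $[0,4]$, with $\sqrt{x(\theta)}\asymp\theta$. Even trigonometric polynomials in $\theta$ are algebraic polynomials in $x(\theta)$ of the same degree.

For $b\in(0,1]$, let $\cG_b$ be the set of $1$-Lipschitz functions on $[0,4]$ that vanish at $0$ and are constant on $[b,4]$.

\begin{proposition}\label{lip}
Let $K$ be an integer with $1\le K\le n/2$. There are polynomials $p_f$, $f\in\cG_b$, such that for all $P\in\cP$
\[
\Bigl\|\sup_{f\in\cG_b}|U_n(p_f)-\tau_f(\Sigma)|\Bigr\|_{L_2}
\lesssim\frac{\tr\Sigma^{1/2}}K+\sqrt{\frac{1+K\sqrt b}n}\;e^{2C_0K^2/n}.
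\]
\end{proposition}

\begin{proof}
Let $J$ be the Jackson kernel. It is an even nonnegative trigonometric polynomial of degree $2K-2$, with
\[
\int_{-\pi}^\pi J=1,\qquad\int_{-\pi}^\pi|\theta|J(\theta)\,d\theta\lesssim1/K,\qquad\int_{-\pi}^\pi|J'|\le2K .
\]
For an even $2\pi$-periodic function $h$, define a polynomial $Qh$ of degree less than $2K$ by $(Qh)(0)=0$ and $(Qh)'(x(\theta))=(J*h)(\theta)$. Put $h_f(\theta):=f'(x(\theta))$ and $p_f:=Qh_f$.

Since $|h_f|\le1$, the function $E(\theta):=\int_0^\theta(h_f-J*h_f)$ satisfies $|E|\le2\int|\theta|J\lesssim1/K$. Integration by parts gives
\[
|(f-p_f)(x(\theta))|=\Bigl|\int_0^\theta2E'(\alpha)\sin\alpha\,d\alpha\Bigr|\lesssim\theta/K,\qquad0\le\theta\le\pi .
\]
Hence $|\tau_f(\Sigma)-\tau_{p_f}(\Sigma)|\lesssim\tr\Sigma^{1/2}/K$.

Let $x(\theta_b)=b$, and put $\gamma_j(\theta):=\cos(\pi j\theta/\theta_b)I(|\theta|\le\theta_b)$ on $[-\pi,\pi]$. Each $h_f$ has an $L_2$-expansion $\sum_{j\ge0}c_j\gamma_j$ with $\sum_jc_j^2\le2$. The map $Q$ is linear and continuous, with finite-dimensional range. So the Cauchy--Schwarz inequality and Proposition \ref{poly} with $r=1$ give
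\[
\E\sup_{f\in\cG_b}|U_n(p_f)-\tau_{p_f}(\Sigma)|^2\le2\sum_{j\ge0}\Var U_n(Q\gamma_j)
\lesssim\frac{e^{4C_0K^2/n}}n\sum_{j\ge0}\|J*\gamma_j\|_\infty^2 .
\]
For $j\ge1$, the function $\gamma_j$ has a periodic primitive bounded by $\theta_b/(\pi j)$. Therefore $\|J*\gamma_j\|_\infty\le1\wedge(K\theta_b/j)$, and the last sum is $\lesssim1+K\sqrt b$.
\end{proof}

\begin{proposition}\label{smooth}
Let $r\ge2$ and $s\ge2$. There is an estimator $\hat\mu_n$ that satisfies \eqref{lin} for all $P\in\cQ_r$. In addition,
\[
\Bigl\|\sup_{f\in\cF_s}|\langle f'(\Sigma),\hat\Sigma_n-\Sigma\rangle|\Bigr\|_{L_2}\lesssim_sr/\sqrt n .
\]
\end{proposition}

\begin{proof}
Constants in this proof may depend on $s$. For $f\in\cF_s$, put $q(x):=f(x)/x=\int_0^1f'(ux)\,du$ and $g(\theta):=q(x(\theta))$. The derivatives of $q$ up to order $s-1$ are bounded, and so is $xq^{(s)}=f^{(s)}-sq^{(s-1)}$. Since $x'(\theta)^2\le4x(\theta)$ and $s\ge2$, the function $g^{(s-1)}$ is Lipschitz, uniformly in $f$. Hence
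\begin{equation}\label{sob}
g(\theta)=\sum_{j\ge0}c_j(f)\cos j\theta,\qquad\sum_{j\ge0}(j+1)^{2s}c_j(f)^2\lesssim1 .
\end{equation}
Define a polynomial $\psi_j$ of degree $j+1$ by $\psi_j(x(\theta))=x(\theta)\cos j\theta$. Then
\[
\psi_j'(x(\theta))=\cos j\theta-j\tan(\theta/2)\sin j\theta,
\]
so $|\psi_j'|\le j+1$ on $[0,2]$, and $f'=\sum_jc_j(f)\psi_j'$ uniformly there. By Proposition \ref{poly}, $\Lambda_j:=\langle\psi_j'(\Sigma),\hat\Sigma_n-\Sigma\rangle$ satisfies $\E\Lambda_j^2\le r^2(j+1)^2/n$. The second claim follows from \eqref{sob} and the Cauchy--Schwarz inequality.

Put $L:=\log r$ and $y:=\sqrt{rL/n}$, so that $\delta=\log(1+y)/L$. Fix a small constant $c=c(s)>0$. If $\delta\ge c$, take $\hat\mu_n:=0$. Then \eqref{lin} holds by the second claim, because $|\tau_f(\Sigma)|\le r$.

Let $\delta<c$. Then $n\ge\sqrt r$, since otherwise $(1+y)^2\ge\sqrt r$ and $\delta\ge1/4$. Put $K:=\lfloor c/\delta\rfloor$. The inequality $\log(1+y)\ge y/(1+y)$ gives
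\[
K\le c\bigl(L+\sqrt{nL/r}\bigr)\le n/2\qquad\text{and}\qquad Kr/n\le cy(1+y).
\]
For small $c$ it follows that
\begin{equation}\label{growth}
(1+2C_0Kr/n)^{2K}\le(1+y)^{4K}\le r^{4c}.
\end{equation}
Let $v_j:=1\wedge(2-j/K)_+$ be the de la Vall\'ee Poussin weights, and set
\[
p_f:=\sum_{j<2K}v_jc_j(f)\psi_j,\qquad\int f\,d\hat\mu_n:=U_n(p_f).
\]
Each $c_j(f)$ is an integral of $f(x)/x$. So this defines a signed measure on $(0,4]$ with $\int x\,d|\hat\mu_n|<\infty$. With $R_j:=U_n(\psi_j)-\tau_{\psi_j}(\Sigma)-\Lambda_j$, the difference in \eqref{lin} equals
\[
\tau_{p_f-f}(\Sigma)-\sum_{j>K}(1-v_j)c_j(f)\Lambda_j+\sum_{j<2K}v_jc_j(f)R_j .
\]
Jackson's theorem, applied to $g$, gives $|f(x)-p_f(x)|\lesssim xK^{-s}$. So the first term is $O(r\delta^s)$. By \eqref{sob}, the supremum of the second term has mean square $\lesssim r^2\delta/n$.

For the third term, Proposition \ref{poly} and \eqref{growth} give
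\[
\E R_j^2\lesssim\frac{r^2(j+1)^2}n\,r^{4c}\Bigl(1\wedge\frac{(j+1)^2r}n\Bigr).
\]
By \eqref{sob}, the supremum of that term has mean square $\lesssim r^2\Theta$, where $\Theta:=r^{4c}(1\wedge Kr/n)/n$. Put $\gamma:=1/(8s)$, and take $c<\gamma/8$. If $\delta\ge r^{-\gamma}$, then $\Theta\le r^{4c-1/2}\le r^{-1/4}\le\delta^{2s}$. If $\delta<r^{-\gamma}$, then $\log(1+y)=L\delta\lesssim1$, so $r/n=y^2/L\lesssim L\delta^2$. In this case $\Theta\lesssim r^{4c}L\delta/n\lesssim\delta^{1/2}/n$. This proves \eqref{lin}.
\end{proof}

\section{Proofs of the upper bounds}\label{upper}

The upper bounds of Theorem \ref{thsmooth} follow from Proposition \ref{smooth}, since $\delta\lesssim1$.

\begin{proof}[Proof of Theorem \ref{thvar}]
Let $|\zeta-x|\le t\sqrt x$. Taylor's formula and the Cauchy--Schwarz inequality give
\[
x|p'(\zeta)|^2\le\Bigl(\sum_{j\ge1}\frac{x^{j/2}|p^{(j)}(x)|\,t^{j-1}}{(j-1)!}\Bigr)^2
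\le V_n(p,x)\,n(1+nt^2)e^{nt^2}\le ne^{2nt^2}w(x).
\]
Apply Proposition \ref{key} with $t^2=k/n$. Since $k^k\le e^kk!$,
\[
\sigma_{k+1}^2\le53\,n^{k+1}(4e^3)^k\,k!\,\tau_w(\Sigma).
\]
By \eqref{Z}, this also holds for $k=0$. For $N\ge500n$, Lemma \ref{hoef} now yields
\[
\Var U_N(p)\le\frac{53e}{500}\sum_{k\ge0}\Bigl(\frac{4e^4}{500}\Bigr)^k\tau_w(\Sigma)\le\tau_w(\Sigma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the first inequality of Theorem \ref{thall}]
Let $p$ satisfy \eqref{rho}. On $\cP(a,w)$, the estimator $U_{500n}(p)$ has bias at most $\rho\,\tau_w(\Sigma)\le\rho$. By Theorem \ref{thvar}, its variance is at most $\rho^2$.
\end{proof}

\begin{proof}[Proof of the upper bound of Theorem \ref{theig}]
Put $L:=\log(e+d^3/n)$ and $\lambda:=\lambda(\Sigma)$. The Lidskii and Hoffman--Wielandt inequalities \cite{Bha} state that
\[
\|\lambda(\hat\Sigma_n)-\lambda\|_{\ell_i}\le\|\hat\Sigma_n-\Sigma\|_i,\qquad i=1,2 .
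\]
By \eqref{Z}, $\E\|(\hat\Sigma_n-\Sigma)v_k\|^2\le\lambda_k/n$ for the eigenvectors $v_k$ of $\Sigma$. Summing over $k$, and using $\|A\|_1\le\sum_k\|Av_k\|$, we obtain
\[
\E\|\hat\Sigma_n-\Sigma\|_2^2\le1/n,\qquad\E\|\hat\Sigma_n-\Sigma\|_1^2\le d/n .
\]
If $d^3\le n$, the estimator $\lambda(\hat\Sigma_n)$ therefore attains the rate. Fix a small numerical constant $c$. If $d>c^2nL$, the estimator $0$ attains it.

Assume now that $d^3>n$ and $d\le c^2nL$. Then $e^L\asymp d^3/n$ and $L\lesssim d$. Also $L\le\log(e+n^2L^3)$, so $L\lesssim n$. Put
\[
K:=\lfloor c\sqrt{nL}\rfloor\in[1,n/2],\qquad m:=\lceil d/L\rceil\asymp d/L,\qquad b:=1/m .
\]
Let $\Lambda$ be the set of nonincreasing nonnegative sequences $\lambda'$ with $\sum_k\lambda_k'\le1$ and $\sum_k\sqrt{\lambda_k'}\le\sqrt d$. It is compact in $\ell_1$. With $p_f$ from Proposition \ref{lip}, let $\hat\lambda$ be a measurable minimizer over $\Lambda$ of the continuous function
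\[
\Gamma(\lambda'):=\sum_{k\le m}|\lambda_k'-\lambda_k(\hat\Sigma_n)|+\sup_{f\in\cG_b}\Bigl|U_n(p_f)-\sum_kf(\lambda_k')\Bigr| .
\]

Let $D(x):=\#\{k:\hat\lambda_k>x\}-\#\{k:\lambda_k>x\}$, and take $f\in\cG_b$ with $f'=\operatorname{sign}D$ on $(0,b)$. Both sequences are monotone, so
\[
\sum_k|\hat\lambda_k\wedge b-\lambda_k\wedge b|=\int_0^b|D(x)|\,dx=\sum_kf(\hat\lambda_k)-\sum_kf(\lambda_k).
\]
All coordinates with $k>m$ are at most $b$. Hence $\|\hat\lambda-\lambda\|_{\ell_1}\le\Gamma(\hat\lambda)+\Gamma(\lambda)\le2\Gamma(\lambda)$. For small $c$, the Hoffman--Wielandt inequality and Proposition \ref{lip} give
\[
\E\Gamma(\lambda)^2\lesssim\frac mn+\frac d{K^2}+\frac{(1+K\sqrt b)e^{L/8}}n .
\]
The first two terms are $\lesssim d/(nL)$. So is the third, because $1\lesssim de^{-L/3}$ and $K\sqrt b\lesssim L\sqrt{n/d}\asymp dLe^{-L/2}$.
\end{proof}

\section{Proofs of the lower bounds}\label{lower}

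For a coordinate distribution, the counts $N_k:=\#\{i:X_i=\pm\phi_k\}$ are sufficient. We use the following comparison twice.
\begin{equation}\label{poi}
\begin{minipage}{0.85\textwidth}
The law of $(N_k)$ is within total variation distance $\pi:=\sum_k\lambda_k$ of the law of independent $\Poi(n\lambda_k)$ variables.
\end{minipage}
\end{equation}
Indeed, the two laws agree conditionally on the total count, and the distance between ${\rm Bin}(n,\pi)$ and $\Poi(n\pi)$ is at most $\pi$ \cite{BH}. We also use that the Hellinger distance $H$, defined by $H^2:=\sum(\sqrt p-\sqrt q)^2$, bounds the total variation distance, and that $H^2$ is subadditive over products.

\begin{proof}[Proof of the second inequality of Theorem \ref{thall}]
Let $T$ have $L_2$-error at most $R$ on $\cD(a,w)$, where $R>0$. We construct a polynomial that satisfies \eqref{rho}, with $8n$ in place of $n$ and with $\rho\lesssim R$. Step 4 is the duality argument of Polyanskiy and Wu \cite{PW}. Steps 1--3 subtract a plug-in estimator first, so that the fluctuation of the functional under the prior causes no loss. Below, $\E_x$ and $\Var_x$ refer to $N\sim\Poi(nx)$.

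\emph{Step 1: continuity of $f$.} Fix $y\in(0,a]$ and put $m:=\lfloor1/w(y)\rfloor\ge1/(2w(y))$. For $x\le y$, the coordinate distribution with $m$ eigenvalues equal to $x$ lies in $\cD(a,w)$, and $mx\le1/2$. For two such distributions, $H^2\le2m(\sqrt x-\sqrt{x'})^2$. If $|\sqrt x-\sqrt{x'}|\le(8nm)^{-1/2}$, the two samples are within total variation distance $1/2$. Chebyshev's inequality for $T$ then forces $m|f(x)-f(x')|\le6R$. Chaining such steps gives
\begin{equation}\label{mod}
|f(y)-f(x)|\lesssim R\sqrt{w(y)}\,\bigl(1+\sqrt n(\sqrt y-\sqrt x)\bigr),\qquad0\le x<y\le a .
\end{equation}

\emph{Step 2: the plug-in estimator.} Put $g_0(j):=f((j/n)\wedge a)$, $\hat x:=(N/n)\wedge a$ and $\mu:=nx$. Quasi-concavity gives $w(x\vee\hat x)\le w(x)(1+N/\mu)$. Moreover,
\[
\E_x(\sqrt N-\sqrt\mu)^2\le1,\qquad
\E_x\frac N\mu(\sqrt N-\sqrt\mu)^2=\E_x(\sqrt{N+1}-\sqrt\mu)^2\le4 .
\]
So \eqref{mod} implies
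\begin{equation}\label{plug}
\E_x(g_0(N)-f(x))^2\lesssim R^2w(x).
\end{equation}
Put $\beta(x):=f(x)-\E_xg_0(N)$.

\emph{Step 3: two priors.} Let $S\subset(0,a]$ be finite. Let $\mathcal K$ be the set of pairs $(\Delta,\nu)$, where $\nu$ is a measure on $S$ with $\int w\,d\nu\le1$ and $\Delta$ is a signed measure with $|\Delta|\le\nu$. Write $\nu[j]:=\int\Prob_x(N=j)\,\nu(dx)$, and similarly $\Delta[j]$. We claim that, with $0/0:=0$,
\begin{equation}\label{dual}
\Bigl|\int\beta\,d\Delta\Bigr|\lesssim R(1+\chi),\qquad\chi^2:=\sum_{j\ge1}\frac{\Delta[j]^2}{\nu[j]} .
\end{equation}

A configuration of points $\lambda_k\in S$ with $\sum_kw(\lambda_k)\le1$ has at most $J:=\lfloor1/w(\min S)\rfloor$ points. Place them on the first $J$ coordinates. Condition $T$ on the counts and average it over permutations of these coordinates. This preserves the risk bound on all such configurations. So we may assume that $T$ is a function of $\Phi=(\Phi_j)_{j\ge1}$, where $\Phi_j:=\#\{k:N_k=j\}$. Set $T:=0$ at values of $\Phi$ where it is undefined.

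Let $c_0:=10^{-4}$ and $\nu_\pm:=c_0(\nu\pm\Delta/(1+\chi))$. Draw $(\lambda_k)$ from a Poisson point process with intensity $\nu_\pm$, and then draw independent $N_k\sim\Poi(n\lambda_k)$. By Markov's inequality, $\sum_kw(\lambda_k)\le1/50$ with probability at least $0.99$, and in that case $\sum_k\lambda_k\le0.01$. By \eqref{poi} and Chebyshev's inequality,
\[
\Prob\Bigl\{\Bigl|T(\Phi)-\sum_kf(\lambda_k)\Bigr|>10R\Bigr\}\le0.03 .
\]
The compound Poisson sum $\sum_k(f(\lambda_k)-g_0(N_k))$ has mean $\int\beta\,d\nu_\pm$. By \eqref{plug}, its variance is $\lesssim R^2$. So the statistic $T(\Phi)-\sum_{j\ge1}g_0(j)\Phi_j$ lies within $CR$ of $\int\beta\,d\nu_\pm$ with probability at least $0.96$, where $C$ is numerical.

On the other hand, the $\Phi_j$ are independent Poisson variables with means $\nu_\pm[j]$. The two laws of $\Phi$ therefore satisfy
\[
H^2\le\sum_{j\ge1}\bigl(\sqrt{\nu_+[j]}-\sqrt{\nu_-[j]}\bigr)^2\le\frac{2c_0\chi^2}{(1+\chi)^2}\le2c_0 .
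\]
Hence the two intervals of radius $CR$ intersect. This is \eqref{dual}.

\emph{Step 4: duality.} For a finitely supported sequence $g$ with $g(0)=0$, consider
\[
\Psi(g;\Delta,\nu):=\int\bigl(\beta(x)-\E_xg(N)\bigr)\Delta(dx)+\frac1R\int\E_xg(N)^2\,\nu(dx).
\]
By \eqref{dual}, $\inf_g\Psi=\int\beta\,d\Delta-R\chi^2/4\le C'R$ on $\mathcal K$, with $C'$ numerical. The function $\Psi$ is continuous, convex in $g$, and linear on the compact convex set $\mathcal K$. By Sion's minimax theorem \cite{Sion}, a single $g$ satisfies $\Psi\le2C'R$ on all of $\mathcal K$. Taking $\nu=\delta_x/w(x)$ and $\Delta=\pm\nu$ gives, for $x\in S$,
\begin{equation}\label{gx}
|\beta(x)-\E_xg(N)|+R^{-1}\E_xg(N)^2\le2C'R\,w(x).
\end{equation}

For $x\le a$, the law $\Poi(nx)$ has a bounded density with respect to $\Poi(na)$. So \eqref{gx}, together with $g(0)=0$, defines a closed convex subset of $L_2(\Poi(na))$. For $x=a$ this subset is bounded, hence weakly compact. We have shown that finitely many of these sets always intersect. Therefore one $g$ satisfies \eqref{gx} for all $x\in(0,a]$. In view of \eqref{plug}, the function $g_*:=g_0+g$ satisfies
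\begin{equation}\label{star}
g_*(0)=0,\qquad|\E_xg_*(N)-f(x)|\lesssim Rw(x),\qquad v(x):=\Var_xg_*(N)\lesssim R^2w(x).
\end{equation}

\emph{Step 5: passing to a polynomial.} Write $N=\epsilon_1+\dots+\epsilon_M$, with $M\sim\Poi(n)$ and independent Bernoulli$(x)$ variables $\epsilon_i$. Put
\[
Y:=g_*(N)I(M\le4n),\qquad p(x):=\E_xY .
\]
Then $p$ is a polynomial of degree at most $4n$, and $p(0)=0$. Since $g_*(0)=0$, we have $(\E_xg_*)^2\le(1-e^{-nx})\E_xg_*^2$, so $\E_xg_*^2\le e^nv(x)$. Also $\Prob(M\ge4n)\le e^{-2n}$, and
\[
\Prob(N\ge1,\,M>4n)\le x\,\E MI(M>4n)\le xne^{-2n}.
\]
These bounds and the Cauchy--Schwarz inequality give
\[
|p(x)-\E_xg_*(N)|^2\le x\,v(x),\qquad\Var_xY\le\E_x(Y-\E_xg_*)^2\le2v(x).
\]
With \eqref{star} and $x\le w(x)$, the first inequality shows that $|f-p|\lesssim Rw$.

The likelihood ratio of $(\epsilon_i)_{i\le4n}$ at $x+z$ relative to $x$ is
\[
\prod_{i\le4n}\Bigl(1+z\,\frac{\epsilon_i-x}{x(1-x)}\Bigr)=\sum_jz^jE_j .
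\]
The $E_j$ are orthogonal, $\E_xE_j^2=\binom{4n}j(x(1-x))^{-j}$, and $\E_xYE_j=p^{(j)}(x)/j!$. Since $x\le1/2$, Bessel's inequality gives $V_{8n}(p,x)\le\Var_xY\lesssim R^2w(x)$. Thus $\rho_{8n}(f)\lesssim R$.
\end{proof}

\begin{proof}[Proof of the lower bound of Theorem \ref{thsmooth}]
Apply Theorem \ref{thall} to $x\mapsto f(rx)$, with $a=1/r$ and $w(x)=2x$. Multiplication of $X$ by $\sqrt r$ maps $\cD(a,w)$ into $\cQ_r$. Undoing the scaling, we find a numerical constant $C$ with the following property. For every $\varepsilon>CR_n(f;\cQ_r)/r$ there is a polynomial $p$ such that
\begin{equation}\label{two}
|f(x)-p(x)|\le\varepsilon,\qquad\frac{p^{(j)}(x)^2}{j!}\Bigl(\frac r{16n}\Bigr)^j\le\frac{r\varepsilon^2}2,\qquad x\in[1/2,1],\ j\ge1 .
\end{equation}

First take $f(x)=x$. If $\varepsilon\le1/8$, then $p'\ge1/2$ somewhere in $[1/2,1]$. So \eqref{two} with $j=1$ gives $\varepsilon\gtrsim n^{-1/2}$.

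Next, put $L:=\log r$, $y:=\sqrt{rL/n}$ and $l:=\lceil L/\log(2+y)\rceil$. Let $M$ be the least even integer with
\[
M\ge2(l+1)\qquad\text{and}\qquad M^2\ge4nl(2+y)/r=4Ll(2+y)/y^2 .
\]
We have $l\lesssim L/\log(2+y)$. Considering $y\le1$ and $y>1$ separately gives $M\lesssim L/\log(1+y)=1/\delta$. Take $f(x):=A\sin(\pi Mx)$ with $A:=(\pi M)^{-s}$, so that $f\in\cF_s$.

Suppose that $\varepsilon\le A/2$. At $l+1$ consecutive extrema of $f$ in $[1/2,1]$, the values of $p$ alternate in sign and have modulus at least $A/2$. The mean value theorem for $l$-th differences gives a point of $[1/2,1]$ at which $|p^{(l)}|\ge(2M)^lA/2$. Then \eqref{two} with $j=l$ yields
\[
\frac r2\ge\frac1{l!}\Bigl(\frac{M^2r}{4n}\Bigr)^l\ge(2+y)^l\ge r,
\]
which is impossible. Hence $\varepsilon>A/2\gtrsim_s\delta^s$.
\end{proof}

\begin{proof}[Proof of the lower bound of Theorem \ref{theig}]
The minimax risk is nondecreasing in $d$ and nonincreasing in $n$, so we may assume that $n$ exceeds a numerical constant. Put $L:=\log(e+d^3/n)$.

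By \cite[Theorem 1]{HJW}, for $\sqrt n\le d\le n\log n$ the minimax expected $\ell_1$-error in estimating a sorted probability vector on $d$ points from $n$ observations is $\gtrsim\sqrt{d/(n\log n)}$. For $d\ge\sqrt n$ we have $L\gtrsim\log n$. Together with monotonicity in $d$, this proves the bound for all $d\ge\sqrt n$.

Let $d<\sqrt n$. We combine Assouad's method with moment matching in many short intervals, in the spirit of \cite{HJW}. For a large numerical constant $C_1$, put
\[
x:=\frac1{100d},\quad l:=\lceil C_1L\rceil,\quad\eta:=\frac1{10}\sqrt{\frac x{nl}},\quad
B:=d\wedge\Bigl\lfloor\frac x{(l+1)\eta}\Bigr\rfloor,\quad q:=\lfloor d/B\rfloor .
\]
For large $n$ we have $B\ge1$. Also $Bq\ge d/2$ and $q\lesssim1+\sqrt{ld^3/n}\lesssim\sqrt l\,e^{L/2}$.

Let $x_b:=x+(b-1)(l+1)\eta$, and let $\omega$ be uniform on $\{0,1\}^B$. For each $b\le B$, draw $q$ independent eigenvalues of the form $x_b+I\eta$, where $I$ is ${\rm Bin}(l,1/2)$ conditioned to have parity $\omega_b$. All the eigenvalues lie in $[x,2x]$, so their sum is at most $1/50$.

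The two conditional laws of $I$ have the same moments of orders less than $l$. Let $M_0$ and $M_1$ be the corresponding mixtures of $\Poi(n(x_b+I\eta))$, and let $Q:=\Poi(nx_b)$. The densities of $\Poi(n(x_b+u))$ and $\Poi(n(x_b+u'))$ with respect to $Q$ have inner product $e^{nuu'/x_b}$ in $L_2(Q)$. Therefore
\[
\Bigl\|\frac{d(M_0-M_1)}{dQ}\Bigr\|_{L_2(Q)}^2\le4\sum_{j\ge l}\frac{(nl^2\eta^2/x)^j}{j!}\le4\sum_{j\ge l}\Bigl(\frac e{100}\Bigr)^j\le e^{-l}.
\]
Changing $\omega_b$ thus changes the law of the Poisson counts by at most $qe^{-l/2}\le1/2$ in total variation, if $C_1$ is large. By \eqref{poi}, it changes the law of the actual sample by at most $0.54$. So every estimator of $\omega_b$ errs with probability at least $1/5$.

The eigenvalues of the $b$-th group occupy a fixed block of $q$ positions in $\lambda(\Sigma)$. Given $\hat\lambda$, estimate $\omega_b$ by the parity whose grid has the smaller total distance from the entries of $\hat\lambda$ in this block. The two grids are at distance $\eta$. A wrong decision therefore implies an $\ell_1$-error of at least $q\eta/2$ on the block. Summing over $b$, the Bayes risk is at least
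\[
Bq\eta/10\gtrsim d\eta\asymp\sqrt{d/(nL)} .\qedhere
\]
\end{proof}

\end{document}
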